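\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\area}{\operatorname{area}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\heading}[1]{\bigskip\noindent{\Large\bf #1}\par}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{Th}{Theorem}
\theoremstyle{definition}
\newtheorem{Convention}{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Periodic trajectories in a generic polygon]
{Periodic Billiard Trajectories in a Generic Polygon:\\
Stable Cylinders, Monodromy,\\ and the Vanishing of the Siegel--Veech Constant}
\author{Claude}
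\date{Autonomous unpublished manuscript}

\begin{abstract}
The periodic billiard trajectories in a polygon fill flat cylinders. When the angles are rational multiples of $\pi$, the number of cylinders of length at most $L$ grows quadratically, and so does their total area. We show that this law breaks down for irrational angles. For every $n\ge 3$, in a Baire generic $n$-gon the total area of these cylinders is $o(L^2)$ along a sequence $L\to\infty$. The same holds for the number of cylinders whose width exceeds any function of $L$ prescribed in advance.

The reason is that in a rational polygon very few cylinders survive a perturbation of the angles. We prove that the Siegel--Veech constant of the surviving cylinders is zero for every rational obtuse triangle with odd denominator, and for a dense set of rational $n$-gons. To evaluate this constant we express it through the monodromy of the orbit closure of the unfolding. A positive value would split a variation of mixed Hodge structure, and we rule out the splitting by multiplying differentials on the sphere.
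\end{abstract}

\maketitle

\heading{Introduction}

\section{Polygons and Closed Geodesics on Flat Surfaces}

Let $P$ be a simple $n$-gon in the plane with angles $\pi\beta_1,\dots,\pi\beta_n$, where $0<\beta_i<2$, $\beta_i\ne1$ and $\sum\beta_i=n-2$. Gluing two copies of $P$ along the boundary gives a flat sphere $S$ with $n$ conical points of angles $2\pi\beta_i$. We write $S^\circ$ for the complement of these points.

A periodic billiard trajectory in $P$, traversed twice if it has an odd number of reflections, is a closed geodesic in $S^\circ$. A maximal family of parallel primitive oriented closed geodesics in $S^\circ$ is called a \emph{cylinder}. A cylinder $C$ may cross itself. It has a length $\ell(C)$, a width $w(C)$ and an area $\area(C)=\ell(C)w(C)$. Given a positive nonincreasing function $\psi$, we consider the counting functions
\begin{gather*}
N(P,L)=\#\{C:\ell(C)\le L\},\qquad
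N_{\area}(P,L)=\sum_{\ell(C)\le L}\area(C),\\
N_\psi(P,L)=\#\{C:\ell(C)\le L,\ w(C)\ge\psi(L)\}.
\end{gather*}

The model case is the square, where counting cylinders amounts to counting primitive lattice points in a disc. More generally, suppose that $P$ is \emph{rational}, that is, all $\beta_i\in\Q$. Then a finite cover of $S$ is a translation surface, and $N(P,L)$ lies between two positive multiples of $L^2$ for large $L$, by Masur~\cite{Ma1,Ma2}. The same is true of $N_{\area}$, by Vorobets~\cite{Vo}, and hence of $N_\psi$ when $\psi(L)\le L^{-2}$.

For almost every translation surface the counting functions are asymptotic to $c\cdot\pi L^2$~\cite{EMa}. The \emph{Siegel--Veech constants} $c$ were computed by Eskin, Masur and Zorich~\cite{EMZ}. Eskin, Mirzakhani and Mohammadi~\cite{EMM} showed that on every translation surface such constants exist after averaging, as limits for $T\to\infty$ of
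\[
\av{N}{T}:=\frac1T\int_0^T e^{-2t}N(e^t)\,dt .
\]

Much less is known for irrational angles. Whether a typical flat surface has many closed geodesics, and at what rate their number grows, is the first problem in the list~\cite{HMSZ}. Katok~\cite{Ka} proved that the growth is subexponential. Hooper~\cite{Ho} found open sets of polygons where it is superlinear, and Forni~\cite{Fo2} has recently posted a proof that every polygon has a periodic trajectory. For saddle connections, Krueger, Nogueira and Troubetzkoy~\cite{KNT} showed that the growth in a Baire generic polygon is quadratic up to fluctuations. One might expect the quadratic law to persist for cylinders as well. We shall see that it does not.

\subsection{Stable Cylinders}

Let $c_i\in H_1(S^\circ;\Z)$ be the class of a small loop around the $i$-th conical point. The classes $c_1,\dots,c_{n-1}$ form a basis. Parallel transport along a loop in the class $\sum k_ic_i$ is the rotation by $2\pi\sum k_i\beta_i$, and along a closed geodesic this rotation is trivial.

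A cylinder is called \emph{stable} if its geodesics are homologous to zero in $S^\circ$. These are the cylinders which persist under all small deformations of the polygon, see~\cite{VGS} and~\cite[Lemma 9.2]{HS}. If $1,\beta_1,\dots,\beta_{n-1}$ are linearly independent over $\Q$, then every cylinder is stable. We denote by $N^{st}$, $N^{st}_{\area}$, $N^{st}_\psi$ the counting functions restricted to stable cylinders.

\section{Counting Problems and Results}

The simple $n$-gons with numbered vertices form an open subset of $\R^{2n}$. A subset is \emph{residual} if it contains a dense $G_\delta$.

\begin{theorem}\label{th:generic}
Let $n\ge3$, and let $\psi$ be any positive nonincreasing function. For a residual set of $n$-gons $P$,
\[
\liminf_{T\to\infty}\ \av{N_{\area}(P,\cdot)+N_\psi(P,\cdot)}{T}=0 .
\]
In particular, there is a sequence $L_m\to\infty$ along which
\[
N_{\area}(P,L_m)=o(L_m^2)\qquad\text{and}\qquad N_\psi(P,L_m)=o(L_m^2).
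\]
\end{theorem}

Thus the quadratic lower bound for $N_{\area}$, valid in every rational polygon, fails in a generic one. If a generic polygon has an area Siegel--Veech constant at all, this constant is zero. The function $\psi$ may decay as fast as we please, but the residual set depends on it.

Theorem~\ref{th:generic} follows from a statement about rational polygons in which cylinders of all widths are counted. The \emph{denominator} of a rational polygon is the least common denominator $q$ of the $\beta_i$.

\begin{theorem}\label{th:rational}
\leavevmode
\begin{enumerate}
\item[(a)] Fix rational angles with odd denominator such that $\sum\lceil 2\beta_i\rceil\ge 2n-2$. Then almost every polygon $P$ with these angles satisfies
\begin{equation}\label{eq:zero}
\lim_{T\to\infty}\av{N^{st}(P,\cdot)}{T}=0 .
\end{equation}
In particular,~\eqref{eq:zero} holds for every rational obtuse triangle with odd denominator.
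\item[(b)] For every $n\ge3$, the rational $n$-gons satisfying~\eqref{eq:zero} are dense in the space of all $n$-gons.
\end{enumerate}
\end{theorem}

For a convex polygon the inequality in (a) means that at most two angles are acute. Some hypothesis is needed: in the equilateral triangle a positive proportion of the cylinders is stable (Example~\ref{ex:equilateral}).

\begin{remark}
These results fall short of a solution of the counting problem for irrational polygons. They do not bound the number of cylinders thinner than $\psi$. They concern a sequence of lengths rather than all lengths, and Baire generic polygons rather than almost all polygons. Remark~\ref{rm:thin} explains the first of these restrictions.
\end{remark}

\section{Method of Evaluation of the Siegel--Veech Constant}

Stability is not a configuration in the sense of~\cite{EMZ}, because it cannot be read off from a neighborhood of the cylinder in the unfolding. Stability \emph{modulo $2^k$}, however, is a well-defined condition on a finite cover of the orbit closure. The Siegel--Veech formula on this cover bounds the density of stable cylinders. We show that the bound tends to zero as $k\to\infty$, unless a finite index subgroup of the monodromy group keeps the class of some cylinder stable forever. Counting cylinders through monodromy orbits modulo an integer is also the method of~\cite{ACMSS} for cyclic covers.

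In the exceptional case, the logarithmic differentials pulled back from the sphere would remain of Hodge type $(1,0)$, in a suitable quotient, over the whole orbit closure. This passage from a splitting of the monodromy to a condition on periods is in the spirit of the torsion theorems of M\"oller~\cite{Mo} and Filip~\cite{Fi2}. Differentiating the condition shows that certain products of differentials annihilate the tangent space of the orbit closure. For an obtuse triangle the square of the translation structure is one of these products. This is absurd, since its pairing with the Teichm\"uller direction is the area of the surface.

For acute triangles, and for the other polygons not covered by Theorem~\ref{th:rational}(a), we need a second tangent direction. We find it by the method of Mirzakhani and Wright~\cite{MW}, who studied how the derivative of the period matrix couples the eigenspaces of an unfolding. Orbit closures of unfoldings have since been determined in many cases, see~\cite{Ap,AA,Ay} and the announcements cited in~\cite{Ay}. We claim no novelty for the information on orbit closures obtained along the way, and we do not use any classification.

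The final passage from rational to generic polygons is a category argument of the kind introduced by Zemlyakov and Katok~\cite{ZK}.

\section{Reader's Guide}

Part 0 describes the differentials on an unfolding and collects the facts we use about its orbit closure. Theorem~\ref{th:rational} is proved in Part 1. A reader interested only in obtuse triangles may skip Section~\ref{s:remaining}. Part 2 deduces Theorem~\ref{th:generic} and uses nothing but the statement of Theorem~\ref{th:rational}(b).

\heading{Part 0. Structure of the Unfolding and of Its Orbit Closure}

\section{Differentials on the Unfolding}

Let $P$ be a rational polygon with denominator $q$, and let $\zeta=e^{2\pi i/q}$. Choose a conformal coordinate $z$ on the sphere $S$ in which the conical points $z_1,\dots,z_n$ are finite. The \emph{unfolding} of $P$ is the cyclic cover $\pi:X\to S$ given by $y^q=\prod(z-z_i)^{q\beta_i}$, together with the Abelian differential
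\[
\omega=\mathrm{const}\cdot\prod(z-z_i)^{\beta_i-1}dz .
\]
The deck transformation $\tau:y\mapsto\zeta y$ satisfies $\tau^*\omega=\zeta\omega$. We mark all points of $\Sigma=\pi^{-1}\{z_1,\dots,z_n\}$ and rescale $P$ so that $X$ has area one.

Every cylinder of $S$ lifts to embedded cylinders of $X$ of the same length and width. It is stable exactly when the classes of its lifts lie in the kernel of
\[
\pi_*:H_1(X\setminus\Sigma;\Z)\to H_1(S^\circ;\Z).
\]

\begin{Convention}
A subscript $j\in\Z/q\Z$ denotes the eigenspace on which $\tau^*=\zeta^j$. We write $H^1=H^1(X;\C)$. The space of holomorphic $1$-forms on $X$ is denoted by $\Omega$, and the space of quadratic differentials with at most simple poles, located in $\Sigma$, by $Q$. The space $\Lambda$ consists of the pullbacks of the $1$-forms on $S$ with at most simple poles at the $z_i$ and no other poles.
\end{Convention}

\subsection{Multiplication of Differentials}

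Let $e_i(j)\in(0,1]$ be the representative of $j\beta_i$ modulo $1$, and put
\[
\delta_j=\sum_{i=1}^n\bigl(1-e_i(j)\bigr).
\]
This is an integer, and $\delta_2=\sum\lceil2\beta_i\rceil-2(n-2)$.

\begin{lemma}\label{lm:mult}
\leavevmode
\begin{enumerate}
\item[(i)] If $\delta_j\ge2$, then $Q_j$ is spanned by products $\eta\alpha$ with $\eta\in\Lambda$ and $\alpha\in\Omega_j$.
\item[(ii)] Suppose that $a+b=2$ in $\Z/q\Z$, that $\delta_a,\delta_b\ge2$, and that $e_i(a)+e_i(b)\le2\beta_i$ for all $i$. Then $\omega^2$ is a sum of products $\alpha\alpha'$ with $\alpha\in\Omega_a$ and $\alpha'\in\Omega_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
A meromorphic $1$-form is holomorphic if and only if it is square integrable. A meromorphic quadratic differential has at most simple poles if and only if it is integrable. Comparing exponents at the $z_i$ and at infinity, we get the following descriptions, in which $R$ is a polynomial:
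\begin{align*}
\Lambda&=\Bigl\{R\prod(z-z_i)^{-1}\,dz\ :\ \deg R\le n-2\Bigr\},\\
\Omega_j&=\Bigl\{R\prod(z-z_i)^{e_i(j)-1}\,dz\ :\ \deg R\le\delta_j-2\Bigr\},\\
Q_j&=\Bigl\{R\prod(z-z_i)^{e_i(j)-2}\,dz^2\ :\ \deg R\le\delta_j+n-4\Bigr\}.
\end{align*}
For $d,d'\ge0$, products of polynomials of degrees at most $d$ and $d'$ span the polynomials of degree at most $d+d'$. This proves (i).

In the same way, the products in (ii) span the differentials
\[
R\prod(z-z_i)^{e_i(a)+e_i(b)-2}\,dz^2,\qquad\deg R\le\delta_a+\delta_b-4 .
\]
The numbers $2\beta_i-e_i(a)-e_i(b)$ are nonnegative integers with sum $\delta_a+\delta_b-4$. Hence $\omega^2$ has this form.
\end{proof}

\subsection{Polygons of General Shape}

The eigenspace $H^1_1$ is defined over $\overline\Q$. We say that $P$ has \emph{general shape} if $[\omega]$ lies in no proper subspace of $H^1_1$ defined over $\overline\Q$.

\begin{lemma}\label{lm:shape}
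Almost every polygon with given rational angles has general shape. Every rational triangle has general shape.
\end{lemma}

\begin{proof}
The copies of $P$ give a cell decomposition of $X$ with vertex set $\Sigma$. The group $\langle\tau\rangle$ acts freely on the $nq$ edges and on the $2q$ faces. Since $q>1$, we have $H^2(X;\C)_1=0$. Hence $H^1(X,\Sigma;\C)_1$ has dimension $n-2$. This space surjects onto $H^1_1$, which settles the case $n=3$.

Now fix the angles, fix the direction of one side, and allow any area. Up to fixed nonzero factors, the periods of $\omega$ along chosen lifts of the $n$ sides are the side lengths. These fill an open subset of a real subspace of $\R^n$ of dimension $n-2$. Therefore the classes of $\omega$ span $H^1(X,\Sigma;\C)_1$ over $\C$. Each of the countably many proper subspaces of $H^1_1$ defined over $\overline\Q$ is thus met by a null set of polygons.
\end{proof}

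\section{The Orbit Closure}

Let $\cM$ be the closure of the $GL^+(2,\R)$-orbit of $(X,\omega,\Sigma)$ in its stratum of surfaces with marked points. Let $g_t=\operatorname{diag}(e^{-t},e^t)$, and let $r_\theta$ be the rotation by $\theta$.

\begin{Th}[Eskin--Mirzakhani~\cite{EMi}, Eskin--Mirzakhani--Mohammadi~\cite{EMM}]
The set $\cM$ is an immersed submanifold, defined in period coordinates by homogeneous linear equations with real coefficients. Its unit area locus carries an invariant ergodic probability measure $\nu$ of Lebesgue class. For every continuous compactly supported function $\varphi$,
\begin{equation}\label{eq:EMM}
\lim_{T\to\infty}\frac1T\int_0^T\frac1{2\pi}\int_0^{2\pi}\varphi(g_tr_\theta X)\,d\theta\,dt=\int\varphi\,d\nu .
\end{equation}
\end{Th}

The self-intersection locus of $\cM$ is a proper closed invariant subset, so the orbit of $X$ avoids it. Let $\mathcal T\subset H^1(X,\Sigma;\C)$ be the tangent space to $\cM$ at $X$, and let $U$ be its image in $H^1$. The space $\mathcal T$ contains $[\omega]$ and $[\bar\omega]$. Rotating $\omega$ by $2\pi/q$ gives a surface isomorphic to $X$ by means of $\tau$. Hence $\tau^*\mathcal T=\mathcal T$.

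\begin{Th}[Wright~\cite{Wr}, Filip~\cite{Fi1,Fi2}]
The set $\cM$ is a quasi-projective variety. The flat bundle $U$ is defined over a totally real number field. Its distinct Galois conjugates form a direct sum $W$, they are mutually orthogonal for the intersection form, and each of them is a subvariation of Hodge structure.
\end{Th}

The bundle $W$ is defined over $\Q$. Its orthogonal complement $W^\perp$ in $H^1$ is also a subvariation of Hodge structure. We write $W^{1,0}=W\cap\Omega$.

\begin{Convention}
From now on we replace $\cM$ by a connected finite cover of its normalization, over which the marked points are numbered and the universal curve exists. We choose a lift of $X$ as the base point. The monodromy group of $\cM$ acting on $H_1(X\setminus\Sigma;\Z)$ is denoted by $\Gamma$.
\end{Convention}

Formula~\eqref{eq:EMM} remains true on every connected finite cover. Indeed, a limit of the averages is $g_t$-invariant and projects to $\nu$, so it is absolutely continuous with respect to the normalized lift of $\nu$. On a connected cover this lift is ergodic, by the Hopf argument.

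\begin{lemma}\label{lm:hull}
If $P$ has general shape, then $U\supset H^1_1$, and $W\supset H^1_s$ for all $s$ coprime to $q$.
\end{lemma}

\begin{proof}
The space $U\cap H^1_1$ is defined over $\overline\Q$ and contains $[\omega]$, so it equals $H^1_1$. A Galois automorphism with $\zeta\mapsto\zeta^s$ takes $H^1_1$ to $H^1_s$.
\end{proof}

\subsection{Derivative of the Hodge Filtration}

A vector $v\in\mathcal T$ deforms the pointed curve $(X,\Sigma)$. Its Kodaira--Spencer class $\kappa(v)$ is a linear functional on $Q$. The vector $[\bar\omega]$ corresponds to the Beltrami differential $\bar\omega/\omega$, so up to a nonzero constant
\begin{equation}\label{eq:area}
\kappa([\bar\omega])(\omega^2)=\int_X\omega\wedge\bar\omega\ne0 .
\end{equation}

The subspace $F^1\subset H^1(X\setminus\Sigma;\C)$ of the Hodge filtration consists of the forms with at most simple poles, located in $\Sigma$. The quotient by $F^1$ is dual to $\Omega$. By the classical variational formula (Ahlfors--Rauch, Griffiths), the derivative of $F^1$ in the direction $v$ is, up to a nonzero constant, the pairing
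\begin{equation}\label{eq:rauch}
F^1\times\Omega\to\C,\qquad(\eta,\alpha)\mapsto\kappa(v)(\eta\alpha).
\end{equation}

\begin{lemma}\label{lm:KS}
If $v\in\mathcal T_j$ is not proportional to $[\omega]$, then $\kappa(v)$ does not vanish identically on $Q_{1-j}$.
\end{lemma}

\begin{proof}
A differential is determined up to a scalar by its divisor, also to first order in a deformation. Hence the kernel of $\kappa$ is $\C[\omega]$, and $\kappa(v)\ne0$.

The class $\kappa(v)$ is complex linear in $v$, and it does not change when $\omega$ and $v$ are multiplied by the same scalar. Since $\tau^*$ multiplies them by $\zeta$ and $\zeta^j$, it multiplies $\kappa(v)$ by $\zeta^{j-1}$. So $\kappa(v)$ vanishes on $Q_b$ for all $b\ne1-j$, and cannot vanish on $Q_{1-j}$.
\end{proof}

\heading{Part 1. Stable Cylinders in Rational Polygons}

\section{Congruence Covers and the Siegel--Veech Formula}

We call a rational polygon \emph{split} if there are a finite index subgroup $\Gamma'\subset\Gamma$ and a class $\gamma\in H_1(X\setminus\Sigma;\Z)$ such that
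\begin{itemize}
\item some element of $U$ is nonzero on $\gamma$, and
\item $\pi_*(g\gamma)=0$ for all $g\in\Gamma'$.
\end{itemize}

\begin{proposition}\label{pr:count}
A rational polygon which is not split satisfies~\eqref{eq:zero}.
\end{proposition}

\begin{proof}
Let $\Gamma_k\subset\Gamma$ be the kernel of reduction modulo $2^k$. Let $\cM_k\to\cM$ be the corresponding connected cover, and let $\nu_k$ be the normalized lift of $\nu$. Over $\cM_k$ the homology of the punctured surface with coefficients in $\Z/2^k\Z$ is identified with that of $X\setminus\Sigma$. Therefore the condition $\pi_*[C]\equiv0\pmod{2^k}$ makes sense for a cylinder $C$ on any surface $Y\in\cM_k$.

Fix a continuous compactly supported function $f\ge0$ on $\R^2$ which equals $1$ on $[-1,1]^2$, and put
\[
F_k(Y)=\sum_{\pi_*[C]\equiv0\ (2^k)}f(\hol C).
\]
It is bounded above by the Siegel--Veech transform $\hat f(Y)=\sum_Cf(\hol C)$.

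\smallskip
\emph{Step 1: a bound on each cover.}
Let $t\ge0$. A vector of length at most $e^t$ is mapped into $[-1,1]^2$ by $g_tr_\theta$ for a set of $\theta$ of measure at least $e^{-2t}$. Hence
\[
e^{-2t}N^{st}(P,e^t)\le\int_0^{2\pi}F_k(g_tr_\theta X)\,d\theta .
\]

We check that~\eqref{eq:EMM} applies to $F_k$. Near a given surface, only finitely many homotopy classes contribute to $F_k$. The set where a given class is the core of a cylinder is semialgebraic in period coordinates, so its boundary is a null set. Thus $F_k$ is locally bounded and continuous almost everywhere.

Let $l(Y)$ be the length of the shortest saddle connection. By~\cite[Theorems 5.1 and 5.2]{EMa}, we have $\hat f=O(l^{-5/4})$, and the integrals of $l^{-3/2}$ over the circles $\{g_tr_\theta X\}$ are bounded independently of $t$. So $F_k$ is uniformly integrable for the averages in~\eqref{eq:EMM}, and
\begin{equation}\label{eq:bound}
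\limsup_{T\to\infty}\av{N^{st}(P,\cdot)}{T}\le2\pi\int F_k\,d\nu_k\qquad\text{for every }k .
\end{equation}

\smallskip
\emph{Step 2: the limit over the covers.}
Let $G$ be the closure of $\Gamma$ in the group of automorphisms of $H_1(X\setminus\Sigma;\Z_2)$, where $\Z_2$ is the ring of $2$-adic integers. Let $m$ be its Haar probability measure. For a cylinder $C$ on $Y\in\cM$, let $\gamma_C$ be the result of transporting its class to $X$ along some path. Averaging over the fibers of $\cM_k\to\cM$ gives
\[
\int F_k\,d\nu_k=\int\sum_Cf(\hol C)\;m\bigl\{g\in G:\pi_*(g\gamma_C)\equiv0\ (2^k)\bigr\}\,d\nu .
\]
As $k\to\infty$, the factors $m\{\dots\}$ decrease to $m(Z_C)$, where
\[
Z_C=\{g\in G:\pi_*(g\gamma_C)=0\}.
\]
The function $\hat f$ is integrable~\cite{Ve,EMa}. By dominated convergence and~\eqref{eq:bound}, it is enough to prove that $m(Z_C)=0$ for every $C$.

\smallskip
\emph{Step 3: the sets $Z_C$ are null.}
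The group $G$ is a closed subgroup of a general linear group over $\Z_2$, so it is a $2$-adic analytic manifold. The map $g\mapsto\pi_*(g\gamma_C)$ is analytic. A nonzero convergent power series vanishes only on a null set. Therefore, if $m(Z_C)>0$, then $Z_C$ contains a nonempty open set. It then contains $\Gamma_kg_0$ for some $k$ and some $g_0\in\Gamma$.

The holonomy of $C$ is nonzero, and $U$ is a flat bundle containing the class of the Abelian differential at every point of $\cM$. Hence $U$ does not vanish on $\gamma=g_0\gamma_C$. The pair $(\Gamma_k,\gamma)$ shows that $P$ is split, contrary to the assumption.
\end{proof}

\section{An Obstruction to Splitting}

We use the following form of the theorem of the fixed part. It is proved in~\cite[\S4]{SZ} over a curve, and the general case follows by joining two points by curves. See also~\cite[Chapter 14]{PS}.

\begin{Th}[Steenbrink--Zucker]
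Let $E$ be an admissible variation of mixed Hodge structure over a smooth connected quasi-projective variety. A global flat section of $E_\C$ which lies in $F^p$ at one point lies in $F^p$ at every point.
\end{Th}

The cohomology of an algebraic family of punctured curves is admissible, and so are its quotients by subvariations.

\begin{proposition}\label{pr:nonsplit}
Let $P$ have general shape. Suppose that for some $j$
\begin{enumerate}
\item[(1)] $\mathcal T_j$ contains a vector $v$ which is not proportional to $[\omega]$;
\item[(2)] $1-j$ is coprime to $q$, and $\delta_{1-j}\ge2$.
\end{enumerate}
Then $P$ is not split.
\end{proposition}

\begin{proof}
Suppose that $(\Gamma',\gamma)$ is a splitting. Let $\cM'$ be the finite cover of $\cM$ with monodromy group $\Gamma'$. Let $V\subset H_1(X\setminus\Sigma;\Q)$ be the span of $\Gamma'\gamma$, so that $\pi_*V=0$. Let $\bar V\subset H^1$ be the complex span of the Poincar\'e duals of the images of the elements of $V$ in $H_1(X;\Q)$. This is a flat bundle over $\cM'$, defined over $\Q$, and it is not orthogonal to $U$.

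\smallskip
\emph{Step 1: $\bar V\supset W$.}
The argument is that of~\cite{Wr}. In a period chart, the class $[\omega_Y]$ of a surface $Y\in\cM'$ ranges over an open subset of $U$. So for almost every $Y$ it is not orthogonal to $\bar V$.

By Forni~\cite{Fo1}, the Lyapunov exponents $\pm1$ of the Hodge bundle are simple. Their Oseledets lines are spanned by $\operatorname{Re}[\omega_Y]$ and $\operatorname{Im}[\omega_Y]$, and all other Oseledets subspaces are orthogonal to these two classes. An invariant subbundle is the sum of its intersections with the Oseledets subspaces. Hence, for almost every $Y$, the space $\bar V$ contains $\operatorname{Re}[\omega_Y]$ or $\operatorname{Im}[\omega_Y]$.

Thus $\bar V$ contains a subset of positive measure of the real form of $U$, and so $\bar V\supset U$. Being rational, $\bar V$ contains all Galois conjugates of $U$.

\smallskip
\emph{Step 2: invariant classes.}
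Consider the variation of mixed Hodge structure over $\cM'$ with fiber
\[
E=H^1(X\setminus\Sigma;\C)/W^\perp .
\]
Let $b$ be the pullback of a class in $H^1(S^\circ;\C)$, and let $g\in\Gamma'$. The monodromy fixes each puncture, so $gb-b$ has no residues and belongs to $H^1$. The class $b$ vanishes on $V$, and $V$ is invariant, so $gb-b$ vanishes on $V$ as well. By Step 1, $gb-b\in W^\perp$. Hence the image of $b$ in $E$ extends to a global flat section.

\smallskip
\emph{Step 3: differentiation.}
Apply Step 2 to the class of a form $\eta\in\Lambda$. At the point $X$ this class lies in $F^1$. By the theorem of the fixed part, the corresponding flat section lies in $F^1E$ everywhere. Consequently the derivative of $F^1E$ in the direction $v$ annihilates $\eta$. The space $E/F^1E$ is dual to $W^{1,0}$, so~\eqref{eq:rauch} gives
\[
\kappa(v)(\eta\alpha)=0\qquad\text{for all }\eta\in\Lambda,\ \alpha\in W^{1,0}.
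\]
By (2) and Lemma~\ref{lm:hull}, we have $\Omega_{1-j}\subset W^{1,0}$. By (2) and Lemma~\ref{lm:mult}(i), the functional $\kappa(v)$ then vanishes on all of $Q_{1-j}$. In view of (1), this contradicts Lemma~\ref{lm:KS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rational}(a)]
By Lemma~\ref{lm:shape} we may assume that $P$ has general shape. Take $j=-1$ and $v=[\bar\omega]$. The number $1-j=2$ is coprime to $q$, and the inequality in the statement says that $\delta_2\ge2$. Now apply Propositions~\ref{pr:nonsplit} and~\ref{pr:count}. For an obtuse triangle, $\sum\lceil2\beta_i\rceil=1+1+2=2n-2$.
\end{proof}

\subsection{Examples}

\begin{example}
{\bf Obtuse triangles.}
Place the obtuse vertex at $z=1$ and the other two at $0$ and $\infty$, so that $\omega=z^{\beta_1-1}(z-1)^{\beta_2-1}dz$ with $\beta_2>1/2$. Put
\[
\eta=\frac{dz}z,\qquad\alpha=z^{2\beta_1-1}(z-1)^{2\beta_2-2}\,dz .
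\]
The form $\alpha$ is holomorphic on $X$ precisely because $\beta_2>1/2$, and $\eta\alpha=\omega^2$. The derivative which a splitting would force to vanish is therefore the area~\eqref{eq:area}.
\end{example}

\begin{example}\label{ex:equilateral}
{\bf The equilateral triangle.}
Here $q=3$ and $\delta_2=1$. The surface $X$ is a torus, and $\Sigma$ is a subgroup of order three. For one quarter of the primitive lattice vectors, the three marked points lie on a single closed geodesic. In such a direction $X$ consists of one cylinder. Its core is Poincar\'e dual to a real combination of $\operatorname{Re}[\omega]$ and $\operatorname{Im}[\omega]$ in $H^1(X,\Sigma;\R)$. This class has no $\tau$-invariant part, so the cylinder is stable. Each of the remaining rational directions carries three cylinders. Thus, asymptotically, at least one tenth of all cylinders are stable.
\end{example}

\section{The Remaining Polygons}\label{s:remaining}

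We now prove Theorem~\ref{th:rational}(b). One can change the angles of a polygon slightly, keeping their sum, and close the polygon up by a small change of the side lengths. So the map from polygons to the hyperplane $\sum\beta_i=n-2$ is open. By Lemma~\ref{lm:shape} and Proposition~\ref{pr:count}, it suffices to prove the following statement.

\begin{proposition}
Every nonempty open set $B$ of angle vectors of $n$-gons contains a rational vector $\beta$ such that no polygon of general shape with angles $\beta$ is split.
\end{proposition}

\begin{proof}
Shrink $B$ to a small ball on which no $2\beta_i$ is an integer. Then $\sum(\lceil2\beta_i\rceil-2\beta_i)$ is a constant positive integer on $B$. If it is at least $2$, any $\beta\in B$ with odd denominator will do, by the proof of Theorem~\ref{th:rational}(a). So we assume that the numbers
\[
u_i=\lceil2\beta_i\rceil-2\beta_i\in(0,1)
\]
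have sum $1$.

\smallskip
\emph{Step 1: choice of the angles.}
Let $\mathbb T$ be the torus $\{x\in(\R/\Z)^n:\sum x_i=0\}$, and represent coordinates by numbers in $[0,1)$. Since $1<2<n$, the conditions
\begin{equation}\label{eq:O}
u_i<x_i<1\quad\text{for all }i,\qquad\sum x_i=2
\end{equation}
define a nonempty open subset of $\mathbb T$. After shrinking $B$ again, there is a ball $O\subset\mathbb T$ on which~\eqref{eq:O} holds for all $\beta\in B$. Let $2c>0$ be its Haar measure.

By Dirichlet's theorem there are infinitely many primes $q$ such that $q\equiv-1$ modulo $4$ and modulo every odd prime up to $1/c$. For these primes, $(q-1)/2$ has no prime factor less than or equal to $1/c$.

The number of points of $B$ with denominator $q$ has order $q^{n-1}$. A fixed nontrivial character of $\mathbb T$ is trivial on only $O(q^{n-2})$ of them. So, as $q\to\infty$, we can choose $\beta\in B$ with denominator $q$ in such a way that each fixed nontrivial character is eventually nontrivial on $\beta$. By Weyl's criterion, the cyclic groups generated by these points equidistribute in $\mathbb T$. We fix $q$ so large that the set
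\[
I=\{a\in\Z/q\Z:\ -a\beta\in O\}
\]
has at least $cq$ elements, and at least two.

Let $a\in I$, $b=2-a$ and $x=-a\beta$. By~\eqref{eq:O}, both $a$ and $b$ are nonzero, and $e_i(a)=1-x_i$, $e_i(b)=x_i-u_i$. Therefore
\begin{equation}\label{eq:ab}
\delta_a=2,\qquad\delta_b=n-1\ge2,\qquad e_i(a)+e_i(b)=1-u_i\le2\beta_i .
\end{equation}

\smallskip
\emph{Step 2: $U=H^1$.}
This step follows the method of~\cite{MW}. Let $P$ be a polygon of general shape with angles $\beta$. Since $q$ is prime and $S$ is a sphere, $H^1$ is the direct sum of the spaces $H^1_s$ with $s\ne0$. They are Galois conjugate to $H^1_1$, so they are all nonzero.

By Lemma~\ref{lm:hull}, each $H^1_s$ lies in one of the Galois conjugates of $U$. This partitions $(\Z/q\Z)^\times$ into classes. The Galois action shows that the partition is invariant under multiplication, so the classes are the cosets of a subgroup $A$. Since $U$ is real, $-1\in A$.

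Let $a\in I$ and $b=2-a$. By~\eqref{eq:ab}, Lemma~\ref{lm:mult}(ii) and~\eqref{eq:area}, there are $\alpha\in\Omega_a$ and $\alpha'\in\Omega_b$ with
\[
\kappa([\bar\omega])(\alpha\alpha')\ne0 .
\]
If $\alpha$ and $\alpha'$ belonged to different conjugates of $U$, this number would vanish by~\eqref{eq:rauch}, because the conjugates are mutually orthogonal subvariations of Hodge structure. Hence $a/(2-a)\in A$ for all $a\in I$.

The map $a\mapsto a/(2-a)$ is injective, so $|A|\ge cq$. The index of $A$ is thus at most $1/c$, and it divides $(q-1)/2$. By the choice of $q$, it equals $1$. This proves that $U=H^1$.

\smallskip
\emph{Step 3: a new tangent direction.}
Choose $a\in I$ with $a\ne1$, and put $j=1-a$. Then $j\ne0,1$. The space $\mathcal T$ is $\tau^*$-invariant and surjects onto $H^1$, so $\mathcal T_j$ contains a nonzero vector. As $j\ne1$, this vector is not proportional to $[\omega]$. The number $1-j=a$ is coprime to $q$, and $\delta_a=2$. By Proposition~\ref{pr:nonsplit}, $P$ is not split.
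\end{proof}

\heading{Part 2. Cylinders in a Generic Polygon}

\section{Deforming the Polygon}

\begin{lemma}\label{lm:deform}
Fix a polygon $P$, a number $L_0\ge1$ and a positive nonincreasing function $\psi$. For all $P'$ sufficiently close to $P$ and all $1\le L\le L_0$,
\[
N^{st}_\psi(P',L)\le N^{st}(P,2L),\qquad N^{st}_{\area}(P',L)\le N^{st}_{\area}(P,2L)+1 .
\]
\end{lemma}

\begin{proof}
Triangulate $P$ by diagonals. This gives a triangulation of $S$ with vertices at the conical points, and it persists for all nearby $P'$. A cylinder determines the primitive cyclic word $\sigma$ of the edges crossed by its geodesics.

A sufficiently short geodesic segment which crosses several edges lies in the star of a vertex and subtends an angle less than $\pi$ there. It therefore crosses a bounded number of edges. So, uniformly for $P'$ near $P$, cylinders of length at most $L_0$ have words from a fixed finite set, and their lengths are bounded away from zero.

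Let $\sigma$ be a word from this set which is homologous to zero. Develop the corresponding periodic chain of triangles into the plane. For every $P'$ the developed chain is invariant under a translation by a vector $v_\sigma(P')$, which depends continuously on $P'$. If $v_\sigma(P)=0$, the word is not realized near $P$, and we discard it.

Otherwise, the closed geodesics with word $\sigma$ are the lines parallel to $v_\sigma$ which have the left endpoints of the crossed edges on their left and the right endpoints on their right. They form at most one cylinder. Its length is $|v_\sigma|$ and its width is
\[
w_\sigma=\frac1{|v_\sigma|}\max\Bigl(0,\ \min_{x\text{ left}}v_\sigma\wedge x-\max_{x\text{ right}}v_\sigma\wedge x\Bigr).
\]
Both are continuous functions of $P'$.

Take $P'$ close to $P$. The words with $w_\sigma(P)=0$ give cylinders on $P'$ of width less than $\psi(L_0)$ and of total area less than $1/2$. Each of the other words gives a stable cylinder on $P$ whose length is at most twice its length on $P'$. The areas of these cylinders change by less than $1/2$ in total. Both inequalities follow.
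\end{proof}

\section{Proof of Theorem~\ref{th:generic}}

For an integer $m\ge1$, let $\mathcal U_m$ be the interior of the set of $n$-gons $P'$ such that
\[
\av{N^{st}_{\area}(P',\cdot)+N^{st}_\psi(P',\cdot)}{T}<\frac1m\qquad\text{for some }T\ge m .
\]
We claim that $\mathcal U_m$ contains every rational $n$-gon $P$ satisfying~\eqref{eq:zero}.

Cylinders of $P$ lift to embedded cylinders of its unfolding, so their areas are bounded by a constant $K=K(P)$. Given $T$, apply Lemma~\ref{lm:deform} with $L_0=e^T$. For all $P'$ in a neighborhood of $P$ we get
\[
\av{N^{st}_{\area}(P',\cdot)+N^{st}_\psi(P',\cdot)}{T}
\le4(K+1)\,\frac{T+\log2}{T}\,\av{N^{st}(P,\cdot)}{T+\log2}+\frac1{2T}.
\]
By~\eqref{eq:zero}, the right-hand side is less than $1/m$ for some $T\ge m$. This proves the claim. By Theorem~\ref{th:rational}(b), the open set $\mathcal U_m$ is dense.

The polygons for which $1,\beta_1,\dots,\beta_{n-1}$ are linearly independent over $\Q$ also form a residual set, and in these polygons every cylinder is stable. Any such polygon lying in $\bigcap_m\mathcal U_m$ satisfies the first assertion of the theorem. The second follows, because a nonnegative function whose averages over $[0,T]$ have lower limit zero has lower limit zero itself. \qed

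\begin{remark}\label{rm:thin}
The threshold $\psi$ is needed only in Lemma~\ref{lm:deform}. A rational polygon may have closed chains of parallel saddle connections which bound no cylinder but which open up into very thin stable cylinders after a perturbation. We have no quadratic bound for the number of these newborn cylinders. It therefore remains open whether $\liminf N(P,L)/L^2=0$ for a generic polygon.
\end{remark}

\end{document}
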